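\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\smallskip}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}
\newcommand{\Hq}{\mathbf H}\newcommand{\bS}{\mathbf S}\newcommand{\bE}{\mathbf E}
\newcommand{\fI}{\mathfrak I}\newcommand{\fF}{\mathfrak F}\newcommand{\fD}{\mathfrak D}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}\newcommand{\fm}{\mathfrak m}
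\newcommand{\fu}{\mathfrak u}
\newcommand{\cV}{\mathcal V}\newcommand{\cK}{\mathcal K}\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\U}{\mathrm U}\newcommand{\SF}{\mathrm{SF}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\sign}{sign}\DeclareMathOperator{\PD}{PD}\DeclareMathOperator{\grad}{grad}
\newcommand{\n}[1]{\lVert #1\rVert}\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the cancellation of wall-crossing for\\ $G_2$--instantons and Seiberg--Witten monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A Fueter section over an associative submanifold makes two counts jump: that of $G_2$--instantons, and that of ADHM Seiberg--Witten monopoles on the associative. We prove that at every regular Fueter section the two jumps cancel. This holds for every rank and charge and for all coclosed $G_2$--structures, with both moduli spaces oriented by one flag structure. It is the identity on which Haydys and Walpuski's version of the Donaldson--Segal program rests. In rank two and charge one it answers a question of Doan and Walpuski and shows that the jump is not the spectral flow, as Joyce's objection to the program assumed.
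\end{abstract}

\section{Introduction}

The idea of counting $G_2$--instantons goes back to Donaldson and Thomas \cite{DT}.

\begin{definition}
Let $Y$ be a closed $7$--manifold with a $G_2$--structure $\phi$ which is \textbf{coclosed}, that is, $\psi:=*\phi$ satisfies $d\psi=0$. A connection $A$ on an $\SU(r)$--bundle is a \textbf{$G_2$--instanton} if $F_A\wedge\psi=0$. It is \textbf{unobstructed} if the self-adjoint elliptic operator
\[
L_A(\xi,a):=\bigl(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\bigr)
\]
on $\Omega^0(Y,\ad E)\oplus\Omega^1(Y,\ad E)$ is invertible.
\end{definition}

The signed count of $G_2$--instantons is not expected to be independent of $\phi$. Let $B$ be a $G_2$--instanton and $P$ an associative submanifold. Donaldson and Segal \cite[Section 6]{DS} predicted that new instantons are born, concentrated along $P$, whenever $P$ carries a \emph{Fueter section}. This is a family of charge $k$ instantons on the normal spaces of $P$ which solves a non-linear Dirac equation. Walpuski \cite{Wal} constructed the new instantons for torsion-free $\phi$.

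Donaldson and Segal proposed to compensate by adding a term $\sum\sign(B)\,w(B,P)$ to the count, with weights $w$ to be determined. Haydys and Walpuski \cite{HW,Hay17} proposed to take for $w$ the number of solutions of the $\mathrm{ADHM}_{r,k}$ Seiberg--Witten equation on $P$; see also \cite{DW19}. Their reason is that these solutions escape to infinity at the same Fueter sections \cite{DW20}.

This can only work if the two jumps have opposite signs. For $(r,k)=(2,1)$ a Fueter section is a nowhere vanishing harmonic spinor $\Psi$, and the equation is the Seiberg--Witten equation with two spinors. Doan and Walpuski \cite{DW21} found that its count jumps by $\chi(\Psi)\sigma(\Psi)$. Here $\chi(\Psi)$ is the sign of the spectral crossing and $\sigma(\Psi)$ is a further sign, which is sensitive to the degree of $\Psi$. The sign on the side of instantons has remained unknown. Joyce \cite[Section 8.4]{Joy} argued that, if it is the spectral flow, then no weights can exist.

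\begin{question}[{cf.\ \cite[Question C.1]{DW21}}]\label{Q}
With which sign does a Fueter section change the count of $G_2$--instantons? Does this change cancel that of the count of monopoles?
\end{question}

We consider the following data, for $t$ near $0$ and $r\ge2$:
\begin{itemize}
\item a smooth family $(\phi_t)$ of coclosed $G_2$--structures on $Y$,
\item a smooth family $(B_t)$ of $G_2$--instantons on an $\SU(r)$--bundle $E$, with $B:=B_0$ unobstructed,
\item a smooth family $(P_t)$ of closed, connected associative submanifolds, with $P:=P_0$, and
\item a Fueter section $\fI$ of charge $k\ge1$ over $P$.
\end{itemize}
Section \ref{S2} recalls the Fueter operator $\fF_t$, its linearization $\fD_\fI$, and the radial vector field $v_0\in\ker\fD_\fI$. Set $\dot\fF:=\partial_t|_{t=0}\fF_t(\fI)$.

\begin{definition}
$\fI$ is \textbf{regular} if $\ker\fD_\fI=\R v_0$ and $\ip{\dot\fF}{v_0}_{L^2}\neq0$. In this case $\chi(\fI)$ denotes the sign of $\ip{\dot\fF}{v_0}_{L^2}$.
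\end{definition}

This is the transversality condition of \cite{Wal,DW20}. A flag structure on $Y$, in the sense of Joyce \cite{Joy}, orients moduli spaces of $G_2$--instantons \cite{JU23,JU25}. In Section \ref{S3} we give a self-contained version of this construction, and we use the same flag structure to orient moduli spaces of monopoles.

\begin{definition}
An \textbf{end} of a moduli space parametrized by $t$ is a half-open arc of regular points which leaves every compact set and along which $t\to0$. Its \textbf{jump} $\Delta$ is $-1$ if it is oriented towards its open end and $+1$ otherwise.
\end{definition}

If a one-dimensional parametrized moduli space is compact apart from finitely many ends, then the signed count changes by the sum of their jumps as $t$ increases through $0$.

\begin{theorem}\label{A}
If $\fI$ is regular, then the following hold.
\begin{enumerate}
\item The parametrized moduli space of $G_2$--instantons with second Chern class $c_2(E)+k\PD[P]$ has an end $\cI$ along which the instantons converge to $B$ away from $P$ and $\fI$ bubbles off along $P$.
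\item The parametrized moduli space of $\mathrm{ADHM}_{r,k}$ monopoles on $P_t$ has an end $\cM$ along which the norm of the spinor tends to infinity and the rescaled monopoles converge to $\fI$.
\item For every flag structure on $Y$,
\[
\Delta(\cI)+\sign(B)\,\Delta(\cM)=0 .
\]
\end{enumerate}
\end{theorem}

In the case considered in \cite{DW21} the jump is explicit.

\begin{theorem}\label{B}
Suppose in addition that the $\phi_t$ are torsion-free and that $(r,k)=(2,1)$, so that $\fI$ is given by a nowhere vanishing harmonic spinor $\Psi$. Then
\[
\Delta(\cI)=-\sign(B)\cdot o(P)\cdot\chi(\Psi)\cdot\sigma(\Psi).
\]
Here $o(P)$ is the sign of the associative $P$ determined by the flag structure; see \eqref{oP}.
\end{theorem}

In particular, the instantons created by harmonic spinors are not counted by the spectral flow. Section \ref{S8} draws two consequences. In Joyce's scenario the jumps add up to zero, provided $b_1(P)>1$ and no singular harmonic $\Z_2$ spinor intervenes. On the other hand, every weight with the correct jumps must have walls other than those of harmonic spinors.

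\begin{remark}
The main point of Theorem \ref{A} is (3). Part (1) is due to Walpuski \cite{Wal} in the torsion-free case. Part (2) is due to Doan and Walpuski \cite{DW20} for the Levi-Civita connection on $P$, which is the one that occurs in that case. We prove both parts here, because we need them in the presence of torsion and need control of the linearizations.
\end{remark}

\begin{remark}
Theorem \ref{A} is a local statement and does not produce an invariant of $Y$. We prove no compactness theorem, and we do not show that $\cI$ is the only end which converges to $\fI$. The effect of singular harmonic $\Z_2$ spinors on $G_2$--instantons \cite[Question C.2]{DW21} remains open; for their effect on monopoles see \cite{Par}.
\end{remark}

\begin{remark}
Allowing torsion makes regular Fueter sections easier to produce. Suppose $B$ is flat and unobstructed. Add to $\psi$ the form $t\,d(\beta\rho^2\vol_P)$, where $\rho$ is the distance to $P$ and $\beta$ is a cut-off function with very small support. This change is $C^0$--small, $P$ stays associative, and $B$ stays an unobstructed instanton. By the proof of Proposition \ref{conn}, the Dirac operators on $P$ are shifted by a non-zero multiple of $t$. Thus, for $(r,k)=(2,1)$, a simple eigenvalue with a nowhere vanishing eigenspinor yields a regular Fueter section, unless it is also an eigenvalue on the normal bundle.
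\end{remark}

The proof of (3) has two parts. Near $\cI$ the small spectrum of $L_A$ is that of $L_B\oplus\fD_\fI$, and near $\cM$ the small spectrum of the monopole operator is that of $\fD_\fI$. This reduces both jumps to the parities of two spectral flows, one on $Y$ and one on $P$ (Sections \ref{S6} and \ref{S7}). To compare these we extend the bubble over a $4$--manifold inside an $8$--manifold bounding $Y$ and localize the index there (Section \ref{S5}). Such an extension can be obstructed, but the ADHM construction provides one after increasing the rank. The parities turn out to agree. The minus sign arises because $\cI$ lies at scale zero whereas $\cM$ lies at scale infinity.

\paragraph{Notation}
$\n{\cdot}$ is the $L^2$--norm. We write $\SF(L\to L')$ for the spectral flow along the linear path between invertible operators. Constants $C$ are independent of the parameters $\lambda\ll1$ and $R\gg1$. The notation $x\lesssim y$ means $x\le C\lvert\log\lambda\rvert^{C}y$.

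\section{Fueter sections and the ADHM Seiberg--Witten equation}\label{S2}

Let $p\colon N\to P$ be the normal bundle. We identify a neighborhood of its zero section with a neighborhood of $P$, and write $y$ for points of $N$ and $\rho:=|y|$. After an isotopy, $P_t=P$, and $N\subset TY|_P$ and its metric are independent of $t$. After gauge transformations, so is the radial parallel transport of $B_t$.

The symbol of $L_A$ is a Clifford multiplication $\gamma$ on the spinor bundle $S=\R\oplus T^*Y$. Along $P$ we have $S=(\R\oplus T^*P)\oplus N$. Normal vectors exchange the summands and tangent vectors preserve them. On the first summand $\gamma$ is the symbol of
\[
\fd(\xi,\alpha):=(d^*\alpha,\ d\xi+*d\alpha),
\]
and $\gamma(e_1)\gamma(e_2)\gamma(e_3)=-1$. On $N$ this product is $+1$, and $\gamma$ identifies $TP$ with $\Lambda^+N$.

A metric connection on $N$ bigrades forms by horizontal and vertical degree. We have
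\[
\psi=\vol_N+\hat\psi_{2,2}+\psi^1+O(\rho^2),
\]
where $\hat\psi_{2,2}\in\Omega^2(P,\Lambda^+N)$ encodes $\gamma$ and the coefficients of $\psi^1$ are linear in $y$.

\begin{prop}\label{conn}
There is a canonical metric connection on $N$ for which $\psi^1_{3,1}=0$. With respect to it $\hat\psi_{2,2}$ is covariantly closed. If $\phi$ is torsion-free, it is induced by the Levi-Civita connection.
\end{prop}

\begin{proof}
Start with the Levi-Civita connection and write $\psi^1_{3,1}=\vol_P\wedge\ip{cy}{dy}$. If $\psi$ is parallel, then $c=0$. Adding $\Omega\in\Omega^1(P,\mathfrak{so}(N))$ to the connection changes $c$ by $\pm\sum_i\gamma(e_i)\Omega(e_i)$. The endomorphisms of this form are those without a component in $\Lambda^-N$. Along $P$, the $(3,2)$--part of $d\psi=0$ equates the skew part of $c$, up to a constant, with the covariant exterior derivative of $\hat\psi_{2,2}$. The latter takes values in $\Lambda^+N$. Hence $c$ can be removed, and we take the $\Omega$ of least norm which does so. The same identity then gives the second assertion.
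\end{proof}

We use this connection, for each $t$. Fix a spin structure on $N$, with spinor bundles $S^\pm$, and let $V$ be a Hermitian bundle of rank $k$ over $P$. Set
\[
\bS:=\Hom(E,S^+\otimes V)\oplus\bigl(N\otimes\fu(V)\bigr).
\]
The action of $\Lambda^+N$ defines $\gamma$ on $\bS$. A connection $A$ on $V$ and $B|_P$ define $\fD_A:=\sum_i\gamma(e_i)\nabla_{e_i}$, which is formally self-adjoint by Proposition \ref{conn}. Define $\mu$ by $\ip{\mu(\Phi)}{\alpha}=\frac12\ip{\gamma(\alpha)\Phi}{\Phi}$ for $\alpha\in T^*P\otimes\fu(V)$.

\begin{definition}
An \textbf{$\mathrm{ADHM}_{r,k}$ monopole} is a solution $(\Phi,A)$ of
\[
\fD_A\Phi=0\quad\text{and}\quad *F_A+\mu(\Phi)=0 .
\]
\end{definition}

This is the equation of \cite{DW19,DW20}, whose Clifford multiplication on $\bS$ is $-\gamma$. It is the gradient of a gauge invariant functional. Its gauge-fixed linearization acts on $\bS\oplus(\R\oplus T^*P)\otimes\fu(V)$ and is
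\[
L^0_A+M_\Phi,\qquad
L^0_A:=\begin{pmatrix}\fD_A&0\\0&\fd_A\end{pmatrix},\quad
M_\Phi:=\begin{pmatrix}0&\fa_\Phi\\ \fa_\Phi^*&0\end{pmatrix},\quad
\fa_\Phi(\xi,\alpha):=\gamma(\alpha)\Phi-\xi\Phi .
\]
Since $\gamma(e_1)\gamma(e_2)=-\gamma(e_3)$ on $\bS$, the endomorphism $M_\Phi$ anticommutes with Clifford multiplication.

We recall the ADHM construction; see \cite[Section 3.3]{DK} and \cite{Mac}. An element $\Phi=(\Psi,\zeta)$ of a fiber $\bS_x$ is \textbf{ADHM data} if $\mu(\Phi)=0$ and its stabilizer in $\U(V_x)$ is trivial. Then $\fa_\Phi$ is injective. The kernels of the maps
\begin{equation}\label{monad}
(\Psi,\ y-i\zeta)\colon E\oplus(S^-\otimes V)\to S^+\otimes V,\qquad y\in N_x,
\end{equation}
with the projected connection, form an ASD instanton $I$ of charge $k$ on $N_x$, framed by $E_x$. This identifies ADHM data modulo $\U(k)$ with the moduli space of framed instantons as a hyperk\"ahler manifold; we normalize the metrics so that they agree. The identification is equivariant under rotations and changes of framing. Scaling $\Phi$ corresponds to dilating $I$, and the tangent space $\ker\fa_\Phi^*$ corresponds to the $L^2$--kernel of $\delta_I=(d_I^*,d_I^+)$.

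A section $\fI$ of the bundle of these moduli spaces is thus the same as a bundle $V$ together with a section $\Phi_0$ of ADHM data, up to isomorphism. Set $\cV:=\ker\fa_{\Phi_0}^*$. There is a unique connection $A_0$ on $V$ for which $\nabla\Phi_0$ takes values in $\cV$. The \textbf{Fueter operator} is
\[
\fF(\fI):=\fD_{A_0}\Phi_0\in\Gamma(\cV),
\]
and $\fI$ is a \textbf{Fueter section} if this vanishes. In that case the linearization $\fD_\fI$ is the compression of $\fD_{A_0}$ to $\cV$, and $v_0:=\Phi_0\in\ker\fD_\fI$. For parameter $t$ we keep $\Phi_0$ fixed and obtain $A_t$ and $\fF_t:=\fF_t(\fI)$.

Using $A_0$, formula \eqref{monad} defines a connection $I$ over the whole of $N$. It has the following properties; cf.\ \cite[Section 6]{DS}, \cite{Hay12}, and \cite[Sections 3 and 4]{Wal}.
\begin{itemize}
\item[(I1)] The curvature component $F_{0,2}$ is anti-self-dual. For a horizontal vector $h$ we have $F_{1,1}(h,\cdot)=\nabla_h\Phi_0$ in $\ker\delta_I=\cV$. Projecting $\nabla^I_h$ to $\ker\delta_I$ and projecting $\nabla_h$ to $\cV$ give the same connection, since both are induced by the Levi-Civita connection of the moduli space.
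\item[(I2)] For $|y|\ge R_0$ we have $I=p^*(B|_P)+i$. The vertical part of $i$ is $O(|y|^{-3})$ and the horizontal part is $O(|y|^{-2})$. Sections of $\ker\delta_I$ are $O(|y|^{-3})$. Each vertical derivative improves these rates by one, and horizontal derivatives preserve them.
\end{itemize}
The rates for $i$ can be read off from \eqref{monad}, whose kernel is the graph of a map of size $O(|y|^{-1})$ for large $|y|$. Nothing in this paragraph uses the Fueter equation or the dimension of $P$.

\section{Orientations}\label{S3}

We assign a sign $\eps(L)$ to every invertible self-adjoint operator $L$ obtained by perturbing one of the two linearizations, in such a way that
\begin{equation}\label{sf}
\eps(L')=(-1)^{\SF(L\to L')}\eps(L).
\end{equation}
The sign of an unobstructed solution is $\eps$ of its linearization.

\subsection{Flag structures}

A \textbf{flag structure} \cite[Section 3.1]{Joy} assigns a sign $\ff(Q,s)$ to each closed oriented $3$--dimensional submanifold $Q\subset Y$ with a nowhere vanishing normal field $s$. The sign does not depend on the orientation of $Q$ and is multiplicative under disjoint union. If $Q$ is null-homologous, it is the parity of the linking number of $Q$ with its push-off $Q_s$. Flag structures exist, and changing $s$ by degree $d$ multiplies $\ff(Q,s)$ by $(-1)^d$. We fix one.

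Let $X$ be a compact oriented $8$--manifold with $\partial X=Y$ and let $\alpha\in H^4(X,\Z)$. Represent the dual class by a chain $Z$ whose boundary is a submanifold $Q\subset Y$. Choose $s$, push $Z$ off to a chain $Z_s$ with boundary $Q_s$, and set
\[
\ff(X,\alpha):=\ff(Q,s)\,(-1)^{Z\cdot Z_s}.
\]
The right-hand side is multiplicative under sums of chains with disjoint boundaries, because the cross terms occur twice. It equals $1$ if $\alpha=0$, by the axiom on linking numbers. Therefore $\ff(X,\cdot)$ is a well-defined homomorphism. If $\alpha$ is a class on the closed manifold $X\cup_Y-X'$, then $\ff(X,\alpha)\ff(X',\alpha)=(-1)^{\alpha^2}$.

\subsection{Instantons}

The following is a version of the constructions in \cite{JU23,JU25}. We use only the formula given here.

We have $\Omega_7^{\rm Spin}(B\SU(r))=0$ and $\Omega_3^{\rm Spin}(B\U(k))=0$. Indeed, the only relevant terms of the Atiyah--Hirzebruch spectral sequences are $H_6(B\SU(r),\Z_2)$ and $H_2(B\U(k),\Z_2)$. They do not survive because $Sq^2c_2=c_3$ and $Sq^2c_1=c_1^2$, respectively.

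Given an $\SU(r)$--bundle over $Y$, extend it to a bundle $\bE$ over a compact spin manifold $X$ with $\partial X=Y$, and attach a cylindrical end. For invertible $L$, let $\ind(\bE,L)$ be the index of a real Dirac operator twisted by $\ad\bE$ which is $\partial_\tau+L$ on the end. Fix once and for all an invertible self-adjoint perturbation of the untwisted Dirac operator on $Y$, and let $\ind_0(X)$ be the corresponding untwisted index. Set
\begin{equation}\label{epsY}
\eps(L):=\ff(X,c_2(\bE))\,(-1)^{\ind(\bE,L)+(r-1)\ind_0(X)}.
\end{equation}
On a closed spin $8$--manifold the index theorem gives
\[
\ind D_{\ad\bE}=2r\ind D_{\bE}-(r^2+1)\hat A+c_2(\bE)^2\equiv(r-1)\hat A+c_2(\bE)^2 \pmod 2 .
\]
By the gluing formula for indices, \eqref{epsY} is independent of $(X,\bE)$; in particular, it is gauge invariant. It satisfies \eqref{sf} by \cite{APS}.

\subsection{Monopoles}

Let $s$ be a unit section of $N$. The map $(\xi,\alpha)\mapsto\gamma(\alpha)s-s\otimes\xi$ is an isomorphism onto $N\otimes\fu(V)\subset\bS$. Using it in place of $\fa_\Phi$ defines an endomorphism $M_s$, which again anticommutes with Clifford multiplication. For $R\gg1$ the operator $L^0_A+RM_s$ is the direct sum of a complex linear operator on $\Hom(E,S^+\otimes V)$ and an invertible operator; see Lemma \ref{gap}. Choose a small $\kappa$ for which $L^0_A+RM_s+\kappa$ is invertible, and set
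\begin{equation}\label{epsP}
\eps(L):=\ff(P,s)^k\,(-1)^{\SF(L^0_A+RM_s+\kappa\,\to\,L)}.
\end{equation}
Complex linear operators have even spectral flow. Thus \eqref{epsP} is independent of $A$, $R$, and $\kappa$, and is gauge invariant. If $s$ changes by degree $d$, then the spectral flow changes by the index of a Dirac operator on $S^1\times P$ twisted by $(S^+-S^-)\otimes\fu(V)$, for a normal bundle of Euler number $\pm d$. This index is $\pm dk^2$, which compensates the change of $\ff(P,s)^k$.

\subsection{One-parameter families}

In both problems we form gradients, gauge conditions, and linearizations using the metric at $t=0$. Changing this metric deforms the linearization at a solution without changing the dimension of its kernel, so it does not affect signs. It multiplies $\fF_t$ by the ratio of the volume forms of $P$, which we absorb into $\fF_t$. This does not change $\dot\fF$.

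Let $c$ be a solution at time $t$, with linearization $L$. Suppose that the spectrum of $L$ in $[-\kappa,\kappa]$ is a single simple eigenvalue $\nu\in(-\kappa,\kappa)$, with unit eigenvector $u$. Let $(c_t)$ be any path through $c$, and let $f$ be the $t$--derivative of the equation along it. Suppose $\ip fu\ne0$, and write $f^\perp:=f-\ip fu u$.

Then $c$ is irreducible, since otherwise $u$ would be a $0$--form and $f$ has no such component. The parametrized moduli space is a smooth curve near $c$, and its tangent line is spanned by
\begin{equation}\label{tangent}
\eps(L+\kappa)\Bigl(\nu,\ \ \nu\,\dot c-\ip fu\,u-\nu L^{-1}f^\perp\Bigr).
\end{equation}
The first entry is the $t$--component, and $L$ is inverted on $u^\perp$. If $\nu\neq0$, the first entry has the sign $\eps(L+\kappa)\sign(\nu)=\eps(L)$. Thus \eqref{tangent} is the usual orientation, for which the local degree of $t$ at an unobstructed solution is its sign.

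\section{Two adiabatic limits}\label{S4}

Write $\n a_D:=\n{Da}+\n a$. The following notion is a form of Post's quasi-unitary equivalence \cite{Post}.

\begin{definition}\label{conv}
Let $D_\lambda$ and $D_\infty$ be self-adjoint operators, and let $J=J_\lambda$ be uniformly bounded maps from the Hilbert space of $D_\infty$ to that of $D_\lambda$. We say that $D_\lambda$ \textbf{converges} to $D_\infty$ if, with $\delta\to0$,
\begin{gather*}
\n{a-JJ^*a}\le\delta\n a_{D_\lambda},\qquad \n{u-J^*Ju}\le\delta\n u_{D_\infty},\\
\bigl|\ip{D_\lambda a}{Ju}-\ip{J^*a}{D_\infty u}\bigr|\le\delta\n a_{D_\lambda}\n u_{D_\infty}.
\end{gather*}
\end{definition}

\begin{lemma}\label{spec}
Suppose $D_\lambda$ converges to $D_\infty$. Let $K$ be a compact interval whose endpoints are not in the spectrum of $D_\infty$ and whose spectral projection $\Pi_\infty$ has finite rank. Then eventually the endpoints are not in the spectrum of $D_\lambda$, its spectral projection $\Pi_\lambda$ has the same rank, and $\n{\Pi_\lambda-J\Pi_\infty J^*}\to0$.

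If the operators are odd for $\Z_2$--gradings preserved by $J$, and $D_\infty$ is Fredholm, then eventually $D_\lambda$ is Fredholm with the same index. All of this remains true if $D_\lambda$ is replaced by $D_\lambda'$ with $\n{(D'_\lambda-i)^{-1}-(D_\lambda-i)^{-1}}\to0$.
\end{lemma}

\begin{proof}
The third inequality gives $\n{(D_\lambda\pm i)^{-1}J-J(D_\infty\pm i)^{-1}}\to0$. By the Stone--Weierstrass theorem, $\n{g(D_\lambda)J-Jg(D_\infty)}\to0$ for every $g\in C_0(\R)$. The first inequality then gives $\n{g(D_\lambda)-Jg(D_\infty)J^*}\to0$. Apply this to functions supported near the endpoints of $K$, and to a function equal to $1$ on $K$ which vanishes on the rest of the spectrum of $D_\infty$. By the second inequality $J$ is asymptotically isometric on the image of $\Pi_\infty$, so the ranks agree. In the graded case take a small interval around $0$ and compare even and odd ranks. Only resolvents were used.
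\end{proof}

In this section manifolds are closed or have a cylindrical end, on which all data are translation invariant.

\subsection{Large spinors}

The first limit is an instance of Witten's localization \cite{Wit}.

\begin{lemma}\label{gap}
Let $D$ be a self-adjoint operator of Dirac type on $\cW^+\oplus\cW^-$ which preserves the summands. Let $M$ be a symmetric endomorphism which exchanges the summands, anticommutes with Clifford multiplication, and is injective on $\cW^+$. Let $\pi$ be the projection onto $\ker M$. Then
\[
\n u_{H^1}+R\n{u-\pi u}\le C\n u_{D+RM}.
\]
As $R\to\infty$, $D+RM$ converges to the compression of $D$ to $\ker M$, with $J$ the inclusion.
\end{lemma}

\begin{proof}
The anticommutator $\{D,M\}$ has order zero and exchanges the summands. Hence $|\ip{\{D,M\}u}u|\le C\n u\n{u^+}\le C\n u\n{Mu}$. Expanding $\n{(D+RM)u}^2$ proves the estimate. For $v\in\Gamma(\ker M)$,
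\[
\ip{(D+RM)u}v-\ip{\pi u}{\pi Dv}=\ip{u-\pi u}{Dv}.
\]
Thus Definition \ref{conv} holds with $\delta=C/R$.
\end{proof}

\subsection{Small bubbles}

Let $(X,\Sigma)$ be either $(Y,P)$, or a spin $8$--manifold together with a $4$--dimensional submanifold with spin normal bundle $N$. Suppose we are given a metric connection on $N$, an $\SU(r)$--connection $B$ on $X$, and a section of ADHM data over $\Sigma$, with associated connection $I$. Suppose we are also given a vertical $1$--form $\fc$ on $N$, with values in the adjoint bundle of $I$, which is $O(|y|^{-2})$ in the sense of (I2).

Write $D_A$ for the real Dirac operator twisted by $\ad A$, plus a fixed symmetric endomorphism of the spinor bundle $S$. In dimension $8$ this endomorphism is assumed to be odd. The operator $L_A$ is of this form.

Fix a small $\rho_0>0$. In radial gauge $B=p^*(B|_\Sigma)+\fb$ with $\fb=O(\rho)$. Let $I_\lambda$ and $i_\lambda$ be the pull-backs of $I$ and $i$ by $y\mapsto y/\lambda$. Let $\fc_\lambda$ be the vertical form with components $\fc(y/\lambda)$. Let $\beta_1$ be a function of $\rho/\lambda$ which vanishes for $\rho\le R_0\lambda$ and is $1$ for $\rho\ge2R_0\lambda$. Let $\beta_2$ be $1$ for $\rho\le\rho_0$ and vanish for $\rho\ge2\rho_0$. As in \cite{Wal}, we graft $I$ into $B$:
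\begin{equation}\label{graft}
A_\lambda:=\begin{cases}I_\lambda+\beta_1\fb+\fc_\lambda&\text{for }\rho\le\rho_0,\\
B+\beta_2(i_\lambda+\fc_\lambda)&\text{for }\rho\ge2R_0\lambda.\end{cases}
\end{equation}

Extend $\rho$ to be a positive constant far from $\Sigma$, and set $w:=(\lambda^2+\rho^2)^{1/2}$. The following vector fields are called \textbf{admissible}: horizontal lifts of vector fields on $\Sigma$ and $w$ times lifts of sections of $N$, both cut off in $3\rho_0\le\rho\le4\rho_0$, and vector fields supported in $\rho\ge\rho_0$. From now on $O(g)$ denotes a term whose derivatives of all orders along admissible vector fields are bounded by multiples of $g$. By (I2), the curvature of $I_\lambda$ satisfies
\[
F_{0,2}=O(\lambda^2/w^4),\qquad F_{1,1}=O(\lambda^2/w^3),\qquad F_{2,0}=O(1),
\]
and $A_\lambda-B=O(\lambda^2/\rho^3)$ for $\rho\ge2R_0\lambda$.

Trivialize $S$ radially. Denote by $D_V$ and $D_H$ the vertical and horizontal parts of the Dirac operator of the connection metric on $N$, twisted by $I_\lambda$. Here $S|_\Sigma$ carries the connection induced by those on $T\Sigma$ and $N$. Taylor expansion gives, for $\rho\le3\rho_0$,
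\begin{equation}\label{taylor}
D_{A_\lambda}=D_V+D_H+T_0+T_1,\qquad T_1=O(\rho)\nabla_H+O(\rho^2)\nabla_V+O(\rho).
\end{equation}
The term $T_0$ is the sum of a vertical derivative with coefficients linear in $y$, an endomorphism pulled back from $\Sigma$, and $\gamma(\fc_\lambda)$. In particular, $D_H+T_0$ is independent of $\lambda$ in the coordinate $y/\lambda$.

For $\lambda=1$ the fiberwise $L^2$--kernels of $D_V$ form a Clifford module $\cK$ over $\Sigma$. It lies in the spinors of negative normal chirality, because $D_V^2=\nabla_V^*\nabla_V$ on those of positive chirality. Let $D_\cK$ be the compression of $D_H+T_0$ to $\cK$. It is of Dirac type.

Define $\iota\colon L^2(\Sigma,\cK)\to L^2(X)$ by $\iota v:=\beta_2\lambda^{-2}v(y/\lambda)$. After composing with an endomorphism $1+O(\lambda)$ of $\cK$, it is an isometry. Set
\[
\pi:=\iota^*\quad\text{and}\quad \n b_*:=\n{\nabla b}+\n{b/w}.
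\]
We have $\iota v=O(\lambda/w^3)v$. On a fiber, the $L^2$--norms of $\lambda/w^3$, $\lambda/w^2$, and $\lambda/w$ are $\lesssim1$, $\lesssim\lambda$, and $\lesssim\lambda$, respectively. Hence, fiberwise,
\begin{equation}\label{proj}
|\pi b|\lesssim\lambda\n{b/w}\quad\text{and}\quad\n{\nabla_V\iota v}+\n{\iota v/w}\le C\lambda^{-1}|v| .
\end{equation}

\begin{prop}\label{bubble}
For $\lambda\ll1$ the following hold.
\begin{enumerate}
\item $D_{A_\lambda}\iota v=\iota D_\cK v+\cR v$, where
\[
\cR v=O(\lambda/w^3)v+O(\lambda/w^2)\nabla v\quad\text{and}\quad\pi\cR v=O(\lambda)v+O(\lambda)\nabla v.
\]
\item If $a=\iota v+b$ with $\pi b=0$, then $\n v_{H^1}+\n b_*\lesssim\n a_{D_{A_\lambda}}$.
\item $D_{A_\lambda}$ converges to $D_B\oplus D_\cK$, with $J(c,v):=\beta_0c+\iota v$. Here $\beta_0$ is a function of $\rho/\sqrt\lambda$ which vanishes for $\rho\le\sqrt\lambda$ and is $1$ for $\rho\ge2\sqrt\lambda$.
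\item If $(X,\Sigma)=(Y,P)$ and $D_A=L_A$, then $\cK=\cV$ and $D_\cK=\fD_\fI$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply \eqref{taylor}. The operator $D_V$ annihilates $v(y/\lambda)$. The part of $(D_H+T_0)v$ orthogonal to $\cK$ has order zero in $v$ and decays like $|y|^{-3}$. The term $T_1$, the cut-off, and the normalization of $\iota$ contribute $O(\lambda/w^2)(v,\nabla v)$. The fiber integral of $(\lambda/w^2)(\lambda/w^3)$ is $O(\lambda)$, and the volume forms of $X$ and $N$ differ by a factor $1+O(\rho)$. This proves both formulas. They also show that $D_\cK$, being the limit of $\pi D_{A_\lambda}\iota$, is formally self-adjoint.

\smallskip
(2) In $\rho\ge\rho_0$ the usual elliptic estimates are uniform. Let $a'$ be $a$ times a cut-off function which is $1$ for $\rho\le2\rho_0$ and is supported in $\rho<3\rho_0$. The Weitzenb\"ock formula on the fibers, applied to $wa'$ and to the component $a'^+$ of positive normal chirality, and Hardy's inequality give
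\[
\n{w\nabla_Va'}\le C(\n{wD_Va'}+\n{a'})\quad\text{and}\quad\n{a'^+/w}\le C\n{D_Va'} .
\]
The anticommutator $\{D_V,D_H\}$ is Clifford multiplication by $F_{1,1}$. It is $O(1/w)$ and reverses normal chirality. Moreover, $D_H^2=\nabla_H^*\nabla_H+O(\rho)\nabla_V+O(1)$. Therefore,
\[
\n{(D_V+D_H)a'}^2\ge\tfrac12\n{D_Va'}^2+\n{\nabla_Ha'}^2-C\n{a'}^2 .
\]
Also $\n{(T_0+T_1)a'}\le C\rho_0(\n{D_Va'}+\n{\nabla_Ha'})+C\n{a'}$. For small $\rho_0$ we conclude that
\[
\n{D_Va'}+\n{\nabla_Ha'}\le C\n a_{D_{A_\lambda}} .
\]
This bounds $\n v_{H^1}$, and with it $\n{\nabla_Hb}$.

For $\lambda=1$, complete the compactly supported sections over a fiber in the norm $\n{\nabla_V\cdot}$. By Hardy's inequality and the decay of $F_{0,2}$, the curvature term in the Weitzenb\"ock formula is compact on this space. Thus $D_V$ has closed range on it, and its kernel is the fiber of $\cK$; see \cite[Section 3]{Wal}. After rescaling and cutting off, we can therefore write $a'=\iota v'+b'$ on each fiber, with
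\[
\n{\nabla_Vb'}+\n{b'/w}\le C(\n{D_Va'}+|v'|).
\]
Now $v=v'+\pi b'$, so \eqref{proj} gives $|v'|\lesssim|v|+\n{D_Va'}$. Finally, $b=(a-a')+b'-\iota\pi b'$. Apply \eqref{proj} once more and integrate over $\Sigma$.

\smallskip
(3) Let $a=\iota\pi a+b$ and $u=(c,v)$ have graph norm at most $1$. By (2), the $L^2$--norm of $b$ over $\rho\le2\sqrt\lambda$ is $\lesssim\sqrt\lambda$. By Hardy's inequality $\n{c/\rho}\le C$, so the same is true of $c$. Moreover, $\beta_0\iota$ has norm at most $C\sqrt\lambda$. This gives the first two inequalities of Definition \ref{conv} with $\delta\lesssim\sqrt\lambda$.

For the third, pair $a$ with
\[
D_{A_\lambda}Ju-JD_\infty u=\gamma(d\beta_0)c+\beta_0O(\lambda^2/\rho^3)c+\cR v .
\]
The first term is bounded in $L^2$. It is supported in $\sqrt\lambda\le\rho\le2\sqrt\lambda$, where $a$ has norm $\lesssim\sqrt\lambda$. The second term has norm at most $C\lambda\n{c/\rho}$. By (1),
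\[
|\ip a{\cR v}|\le\n{\pi a}\n{\pi\cR v}+\n{b/w}\n{w\cR v}\lesssim\lambda .
\]

(4) Here $D_V=\delta_I+\delta_I^*$, up to a constant factor on $\Lambda^+$. Thus $\cK=\cV$. Let $v,v'$ be smooth. The section $\iota v$ differs from the corresponding vertical $1$--form $a$ by $O(\lambda/w^2)$. This difference has norm $\lesssim\lambda$, and $L_{A_\lambda}$ applied to it has norm $\lesssim1$. Hence
\[
\ip{L_{A_\lambda}\iota v}{\iota v'}=\ip{*(\psi\wedge d_{A_\lambda}a)}{a'}+o(1).
\]
The $(0,2)$--part of $d_{A_\lambda}a$ pairs only with $\psi_{3,1}=O(\rho^2)$, and its $(2,0)$--part is $O(\rho)|a|$. Both contribute $o(1)$. The $(1,1)$--part contributes $\sum_i\ip{\gamma(e_i)\nabla_{e_i}v}{v'}+o(1)$. By (I1) this is $\ip{\fD_\fI v}{v'}+o(1)$.
\end{proof}

\section{Comparison of the orientations}\label{S5}

Return to the situation of Theorem \ref{A}, and write $L^0:=L^0_{A_0}$ and $M:=M_{\Phi_0}$. Fix $\kappa>0$ such that $[-\kappa,\kappa]$ contains no eigenvalue of $L_B$ and no non-zero eigenvalue of $\fD_\fI$. By Section \ref{S4}, the following two signs are defined and constant for $\lambda\ll1$ and $R\gg1$:
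\[
\eps_\cI:=\eps(L_{A_\lambda}+\kappa)\quad\text{and}\quad\eps_\cM:=\eps(L^0+RM+\kappa).
\]
They do not change if $\kappa$ is decreased.

\begin{prop}\label{parity}
$\eps_\cI=\sign(B)\,\eps_\cM$.
\end{prop}

\begin{proof}
\step1{We may replace $E$ by $E\oplus\C^j$ for any $j$.}

Equip $\C^j$ with the product connection, and extend $\Phi_0$ by zero. This replaces $A_\lambda$ by its sum with the product connection. Choose $\kappa$ such that $-\kappa$ also avoids the spectra of the new limit operators. We have
\[
\ad(E\oplus\C^j)=\ad E\oplus\Hom(\C^j,E)\oplus\R^{j^2},
\]
and the middle summand is complex. Evaluate \eqref{epsY} on a split extension. This shows that $\eps(L_A+\kappa)$ changes by a factor which does not depend on the bundle or on $A$. Thus $\eps_\cI\cdot\eps(L_B+\kappa)$ is unchanged. On $P$ the operators only acquire a complex linear summand, so $\eps_\cM$ is unchanged as well.

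\step2{After increasing $j$, the bubble extends over a bordism.}

Trivialize $E|_P$. Trivialize $N$ compatibly with its spin structure, and let $s$ be the first vector of the frame. This gives $P$ a spin structure. Choose a compact spin manifold $\Sigma_0$ with $\partial\Sigma_0=P$ over which $V$ extends. Attach $\Sigma_0\times D^4$ to $Y\times[0,1]$ along the tubular neighborhood $P\times D^4\subset Y\times\{1\}$, and extend $E$ trivially. Close off the new boundary using $\Omega_7^{\rm Spin}(B\SU(r))=0$. The result is a pair $(X,\bE)$ bounding $(Y,E)$, and a submanifold $\Sigma\cong\Sigma_0$ bounding $P$ to whose normal bundle the frame extends.

For large $j$ there is a map $\Psi_1\colon\C^j\to S^+\otimes V$ over $\Sigma$ with $\Psi_1\Psi_1^*=1$. It satisfies $\mu(\Psi_1)=0$. The map $\mu$ is quadratic and additive over the summands of $\bS$. Hence, with $\Phi_0=(\Psi,\zeta)$,
\[
\Phi_\theta:=(\cos\theta\,\Psi\oplus\sin\theta\,\Psi_1,\ \cos\theta\,\zeta),\qquad 0\le\theta\le\pi/2,
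\]
lies in $\mu^{-1}(0)$. For $\theta>0$ its first component is surjective, so its stabilizer is trivial. Let $\theta$ run from $0$ to $\pi/2$ along a collar of $P$, and use $\Phi_{\pi/2}$ on the rest of $\Sigma$. This extends $\Phi_0$ to a section $\Phi$ of ADHM data over $\Sigma$.

Extend the metric, the connections, and $\fc$, and attach cylindrical ends. Choose the term of order zero in $D_A$ such that $D_A$ is $\partial_\tau+L_A+\kappa$ on even spinors over the end. Grafting as in \eqref{graft} yields a connection on a bundle $\bE'$ with $c_2(\bE')=c_2(\bE)+k\PD[\Sigma]$, which is $A_\lambda$ on the end.

\step3{We have $\eps_\cI=\sign(B)\,\ff(P,s)^k\,(-1)^{\ind D_\cK}$.}

On the end $D_\cK$ is $\partial_\tau+\fD_\fI+\kappa$, by Proposition \ref{bubble}(4). Hence $D_B\oplus D_\cK$ is Fredholm. By Proposition \ref{bubble}(3) and Lemma \ref{spec},
\[
\ind(\bE',L_{A_\lambda}+\kappa)=\ind(\bE,L_B+\kappa)+\ind D_\cK .
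\]
Since $s$ extends over $\Sigma$ without zeros, $\ff(X,\PD[\Sigma])=\ff(P,s)$. The claim follows from \eqref{epsY} and Step 1.

\step4{We have $\eps_\cM=\ff(P,s)^k\,(-1)^{\ind D_\cK}$.}

The frame identifies $\R\oplus\Lambda^+N$ with $\Hq$. Let $\mathcal T$ be a $\Z_2$--graded bundle of $\Hq$--modules over $\Sigma$. The graded tensor product $S_\Sigma\otimes_\Hq\mathcal T$ is a graded Clifford module, and odd $\Hq$--linear endomorphisms of $\mathcal T$ anticommute with its Clifford multiplication. Over the end the $G_2$--structure identifies the spinor bundle of $P$ with $S^+=\Hq$, and hence the even half of $S_\Sigma\otimes_\Hq\mathcal T$ with $\mathcal T$.

For $\mathcal T=\Hq\oplus N$ this module is the spinor bundle of $X$ along $\Sigma$, and $D_V$ is induced by $\delta_I+\delta_I^*$. Thus $\cK=S_\Sigma\otimes_\Hq\ker\fa_\Phi^*$. Now take
\[
\mathcal T=\bigl(\Hq\otimes\fu(V)\bigr)\oplus\bS .
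\]
Let $D$ be a self-adjoint odd operator of Dirac type on $S_\Sigma\otimes_\Hq\mathcal T$ which is $\partial_\tau+L^0+\kappa$ on the end. We can arrange that $D$ preserves the three summands of $\mathcal T$ and is complex linear on $\Hom(E,S^+\otimes V)$.

Both $M_\Phi$ and $M_s$ are defined over all of $\Sigma$ and satisfy the hypotheses of Lemma \ref{gap}. The compression of $D$ to $\ker M_\Phi=\cK$ has the same symbol as $D_\cK$ and agrees with it on the end. The compression of $D$ to $\ker M_s$ is complex linear. By Lemmas \ref{gap} and \ref{spec}, for $R\gg1$,
\[
\ind(D+RM_\Phi)=\ind D_\cK\quad\text{and}\quad\ind(D+RM_s)\in2\Z .
\]
These two operators have the same symbol. Their indices therefore differ by the spectral flow between their limits on the end, $L^0+RM_s+\kappa$ and $L^0+RM+\kappa$. The claim follows from \eqref{epsP}. Together, Steps 3 and 4 prove the proposition.
\end{proof}

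\section{The end of the moduli space of instantons}\label{S6}

\begin{prop}\label{inst}
The end $\cI$ of Theorem \ref{A}(1) exists, and $\Delta(\cI)=-\eps_\cI\,\chi(\fI)$.
\end{prop}

\begin{proof}
The idea of weighting the directions along and transverse to $\cV$ differently is taken from \cite{Wal}.

\step1{For a suitable choice of $\fc$, the grafted connections $A_{t,\lambda}$ satisfy
\begin{equation}\label{error}
e_t:=*(\psi_t\wedge F_{A_{t,\lambda}})=\lambda\,\iota\fF_t+O(\lambda^2/w^2),
\end{equation}
and this may be differentiated in $t$.}

We graft $\Phi_0$ into $B_t$, using the connections for the parameter $t$. The restriction of $I$ to the fibers does not depend on $t$. Hence $\partial_tA_{t,\lambda}=O(1)$, and we may use the maps $\iota$ and $\pi$ for $t=0$ throughout.

For $2R_0\lambda\le\rho\le\rho_0$, (I2) gives
\[
F_{A_{t,\lambda}}=F_{B_t}+F_{0,2}+F_{1,1}+d_V\fc_\lambda+O(\lambda^2/w^2),
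\]
where $d_V$ is the fiberwise derivative coupled to $I_\lambda$. For $\rho\le2R_0\lambda$ the same holds without $F_{B_t}$. For $\rho\ge\rho_0$ the curvature is $F_{B_t}+O(\lambda^2)$. Now $F_{B_t}\wedge\psi_t=0$, $F_{0,2}$ is anti-self-dual, and $\psi^1_{3,1}=0$. Therefore,
\[
\psi_t\wedge F_{A_{t,\lambda}}=\hat\psi_{2,2}\wedge F_{1,1}+\bigl(\psi^1_{2,2}\wedge F_{0,2}+\hat\psi_{2,2}\wedge d_V\fc_\lambda\bigr)+O(\lambda^2/w^2).
\]
By (I1) the first term yields $\lambda\iota\fF_t$. The bracket vanishes for all $\lambda$ if $\fc$ solves a fiberwise equation $\delta_I\fc=g$, with a given $g=O(|y|^{-3})$. Take $\fc:=\delta_I^*(\delta_I\delta_I^*)^{-1}g$. Up to constants $\delta_I\delta_I^*$ is $\nabla^*\nabla$, so the maximum principle gives $(\delta_I\delta_I^*)^{-1}g=O(|y|^{-1})$. Rescaled elliptic estimates give $\fc=O(|y|^{-2})$. The same argument applies to horizontal derivatives and to $t$--derivatives.

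\step2{Estimates with derivatives.}

Fix $m=8$ and a finite set of admissible vector fields which generates all of them. Let $\n\cdot_m$ be the sum of the $L^2$--norms of the derivatives of order at most $m$ along these fields. Set $\n b_{*,m}:=\n{\nabla b}_m+\n{b/w}_m$. The Sobolev inequality, on boxes of horizontal size $1$ and vertical size $w$, gives $\sup w^2|f|\le C\n f_4$. Consequently,
\begin{equation}\label{product}
\n{fg}_m\le C\n{f/w}_m\n{g/w}_m .
\end{equation}
Write $L:=L_{A_{0,\lambda}}$. We claim that, if $\pi b=0$, then
\begin{equation}\label{fast}
\n b_{*,m}\lesssim\n{Lb}_m\quad\text{and}\quad\n{\pi Lb}_{H^m}\lesssim\lambda\n b_{*,m}.
\end{equation}

The second estimate follows from $\pi Lb=\cR^*b$ and Proposition \ref{bubble}(1). For the first, start with $m=0$. Pair $b$ with $L(\beta_0c)$ for $c\in H^1$, as in the proof of Proposition \ref{bubble}(3). Since $L_B$ is invertible, this yields $\n b\lesssim\n{Lb}+\sqrt\lambda\n{b/w}$. Proposition \ref{bubble}(2) then gives $\n b_*\lesssim\n{Lb}$.

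Now let $b'$ be an admissible derivative of $b$ of order $j\geq1$. The commutator of $L$ with an admissible derivative is $O(1)\nabla+O(1/w)$. Thus $\n{Lb'}+\n{b'}\lesssim\n{Lb}_j+\n b_{*,j-1}$. Differentiate $\pi b=0$ horizontally and integrate by parts vertically. This expresses $\pi b'$ as fiber integrals of derivatives of $b$ of lower order against terms $O(\lambda/w^3)$. Hence $\n{\pi b'}\lesssim\lambda\n b_{*,j-1}$. Proposition \ref{bubble}(2) and \eqref{proj} now give $\n{b'}_*\lesssim\n{Lb}_j+\n b_{*,j-1}$, and \eqref{fast} follows by induction.

\step3{The linear problem.}

Consider triples $z=(t,v,b)$ with $v\perp v_0$ and $\pi b=0$. Define
\begin{align*}
\n z_{\mathcal X}&:=\lambda|t|+\n v_{H^{m+1}}+\sqrt\lambda\,\n b_{*,m},\\
\n f_{\mathcal Y}&:=\n{\pi f}_{H^m}+\sqrt\lambda\,\n{f-\iota\pi f}_m,\\
\mathbf Lz&:=\lambda t\,\iota\dot\fF+L(\iota v+b).
\end{align*}
We claim that $\mathbf L$ is invertible and $\n{\mathbf L^{-1}}\lesssim1$. Let $f=\mathbf Lz$. Since $\fI$ is regular, $(t,v)\mapsto t\dot\fF+\fD_\fI v$ is an isomorphism. Proposition \ref{bubble}(1) and \eqref{fast} therefore give
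\begin{align*}
\lambda|t|+\n v_{H^{m+1}}&\lesssim\n{\pi f}_{H^m}+\lambda\n b_{*,m},\\
\n b_{*,m}&\lesssim\n{f-\iota\pi f}_m+\n v_{H^{m+1}} .
\end{align*}
Thus $\n z_{\mathcal X}\lesssim\n f_{\mathcal Y}$. For fixed $\lambda$ the norms are equivalent to ordinary Sobolev norms, and $\mathbf L$ is Fredholm of index zero. This proves the claim.

\step4{The non-linear problem.}

Write $\iota v+b=(\xi,a)$ and $A:=A_{t,\lambda}+a$. We solve
\[
d^*_{A_{t,\lambda}}a=0\quad\text{and}\quad *(\psi_t\wedge F_A)+d_A\xi=0 .
\]
By the Bianchi identity and $d\psi_t=0$, the two terms of the second equation are $L^2$--orthogonal. Hence solutions are $G_2$--instantons. The system has the form
\[
e_t+L_t(\iota v+b)+Q_t(\iota v+b)=0,
\]
with $L_0=L$ and $Q_t$ algebraic and quadratic.

Along $P$ the form $\partial_t\psi_t$ lies in $\Lambda^2T^*P\otimes\Lambda^+N$, and $d_I^+v=0$. Hence the large term $d_V\iota v$ drops out of $(\partial_tL_t)\iota v$, and
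\begin{equation}\label{dt}
\n{(\partial_tL_t)(\iota v+b)}_m\lesssim\n v_{H^{m+1}}+\n b_{*,m}.
\end{equation}
The same holds for $m=0$. By \eqref{product}, the bilinear form of $Q_t$ satisfies
\begin{gather*}
\n{Q_t(\iota v,\iota v')}_m\lesssim\lambda^{-2}\n v_{H^m}\n{v'}_{H^m},\qquad
\n{Q_t(\iota v,b)}_m\lesssim\lambda^{-1}\n v_{H^m}\n b_{*,m},\\
\n{Q_t(b,b')}_m\lesssim\n b_{*,m}\n{b'}_{*,m}.
\end{gather*}
The same bounds hold for $\partial_tQ_t$. Three vertical $1$--forms pair only with $\psi_{3,1}$, which vanishes along $P$. So the projection of the first term gains a factor $O(\rho)$, and
\[
\n{\pi Q_t(\iota v,\iota v')}_{H^m}\lesssim\lambda^{-1}\n v_{H^m}\n{v'}_{H^m}.
\]
Altogether, $Q_t$ has norm $\lesssim\lambda^{-3/2}$ as a bilinear map from $\mathcal X$ to $\mathcal Y$.

Write the system as $\mathbf Lz+e_0+\mathcal N(z)=0$. By \eqref{error} we have $\n{e_0}_{\mathcal Y}\lesssim\lambda^2$ and $\n{\partial_te_t-\lambda\iota\dot\fF}_m\lesssim\lambda|t|+\lambda^2$. On the ball $\n z_{\mathcal X}\le\lambda^{7/4}$ we have $|t|\le\lambda^{3/4}$. The above estimates show that on this ball $\mathcal N$ has Lipschitz constant $\lesssim\lambda^{1/4}$. By the contraction principle there is a unique solution in the ball. It depends continuously on $\lambda$, it is smooth by elliptic regularity, and $\n z_{\mathcal X}\lesssim\lambda^2$. In particular,
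\begin{equation}\label{size}
|t|\lesssim\lambda,\qquad|\iota v|\lesssim\lambda^3/w^3,\qquad|b|\lesssim\lambda^{3/2}/w,
\end{equation}
and the last two bounds hold for admissible derivatives of order at most $4$. These instantons converge as asserted in Theorem \ref{A}(1).

\step5{The linearization $L'$ at the solution has exactly one eigenvalue $\nu$ in $[-\kappa,\kappa]$. Moreover, $\nu\to0$, the unit eigenvector is $u=\iota v_0/\n{v_0}+o(1)$, and $\eps(L'+\kappa)=\eps_\cI$.}

Write $L'-L=W_1+W_2$, where $W_1$ is the term of order zero coming from $\iota v$. By \eqref{dt}, \eqref{size}, and Proposition \ref{bubble}(2), $\n{W_2a'}\lesssim\sqrt\lambda\n{a'}_L$. By \eqref{size}, $|W_1|\lesssim\min\{1,\lambda/w\}$. As in Step 4, $\n{\pi W_1\iota}\lesssim\lambda$. Hence
\[
|\ip{W_1a'}{a''}|\lesssim\lambda\n{a'}_L\n{a''}_L .
\]
For $s\in[0,1]$ the graph norms of $L$ and $L+s(L'-L)$ are therefore equivalent up to powers of $\lvert\log\lambda\rvert$. By the resolvent identity their resolvents differ by $\lesssim\sqrt\lambda$. Apply Lemma \ref{spec} and Proposition \ref{bubble}, uniformly in $s$. In particular, no eigenvalue crosses $-\kappa$ as $s$ varies.

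\step6{The orientation of the end.}

Apply \eqref{tangent} to the path $A_{t,\lambda}+a$, with $\lambda$ and $a$ fixed. Then $\dot c=O(1)$. By \eqref{error}, \eqref{dt}, and Step 4,
\[
f=\lambda\bigl(\iota\dot\fF+o(1)\bigr)\quad\text{in }L^2.
\]
Thus $\ip fu\ne0$, and the moduli space is a smooth curve. The second entry of \eqref{tangent} is
\[
\eps_\cI\,\nu\,\dot c-\eps_\cI\,\lambda\Bigl(\frac{\ip{\dot\fF}{v_0}}{\n{v_0}^2}\,\iota v_0+o(1)\Bigr).
\]

To see in which direction this points, consider the gauge invariant function $\fm(A):=\int_Y|F_A|^4$. Let $G$ be the fiberwise gradient of $\int_{N_x}|F|^4$ at $I$. Dilation by $s$ multiplies this integral by $s^{-4}$, and $v_0$ generates the dilations. Hence $\ip G{v_0}<0$.

By \eqref{size}, the difference between $F_A$ and the $(0,2)$--curvature of $I_\lambda$ is $\lesssim1+\lambda/w^2$, and so is $w$ times its derivative. Insert this into $\grad\fm=4d_A^*(|F_A|^2F_A)$. It follows that $\lambda^4\fm(A)$ has a positive limit, that $\n{\grad\fm}_{L^1}\lesssim\lambda^{-3}$, and that
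\[
\lambda^5\grad\fm=\beta_2\lambda^{-2}G(y/\lambda)+o(1)\quad\text{in }L^2 .
\]
Therefore the derivative of $\fm$ along \eqref{tangent} is
\[
-\eps_\cI\,\lambda^{-4}\Bigl(\frac{\ip{\dot\fF}{v_0}\ip G{v_0}}{\n{v_0}^2}+o(1)\Bigr).
\]
It is non-zero and has the sign $\eps_\cI\chi(\fI)$.

Our solutions thus form a continuous path in a smooth curve on which $\fm$ is strictly monotone, and $\fm\to\infty$ as $\lambda\to0$. Hence they sweep out an end $\cI$. It is oriented towards its open end if and only if $\eps_\cI\chi(\fI)=+1$.
\end{proof}

\section{The end of the moduli space of monopoles}\label{S7}

\begin{prop}\label{mono}
The end $\cM$ of Theorem \ref{A}(2) exists, and $\Delta(\cM)=\eps_\cM\,\chi(\fI)$.
\end{prop}

\begin{proof}
We follow the scheme of Section \ref{S6}. Now $\pi$ is the projection onto $\cV=\ker M$, and $\n\cdot_m$ is the $H^m$--norm. We look for solutions of the form $(R\Phi_0,A_t)+v+b$, with $v\in\Gamma(\cV)$ orthogonal to $v_0$ and $b\in\Gamma(\cV^\perp)$.

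The $0$--form component of $b$ enters through the infinitesimal gauge action. That term is orthogonal to the gradient of a gauge invariant functional, so it vanishes at solutions. Since $\mu(\Phi_0)=0$ for all $t$, the gauge-fixed equation reads
\[
\mathbf Lz+*F_{A_0}+\mathcal N(z)=0\quad\text{with}\quad\mathbf Lz:=Rt\,\dot\fF+(L^0+RM)(v+b).
\]
The remainder $\mathcal N$ consists of the following terms:
\begin{itemize}
\item $R(\fF_t-t\dot\fF)+*(F_{A_t}-F_{A_0})$,
\item $t$ times an operator of order one, and $Rt$ times an operator of order zero, applied to $v+b$, and
\item an algebraic quadratic term in $v+b$.
\end{itemize}
The coefficients of the last three are smooth in $t$ and independent of $R$.

By Lemma \ref{gap} and induction on $m$, we have $\n b_{m+1}+R\n b_m\le C\n{(L^0+RM)b}_m$. Clifford multiplication preserves $\cV$, so the off-diagonal blocks of $L^0$ have order zero. Thus, for $f=\mathbf Lz$,
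\begin{align*}
R|t|+\n v_{m+1}&\le C(\n{\pi f}_m+\n b_m),\\
\n b_{m+1}+R\n b_m&\le C(\n{f-\pi f}_m+\n v_m).
\end{align*}
As $\mathbf L$ has index zero, it has a uniformly bounded inverse with respect to the norms
\[
R|t|+\n v_{m+1}+R^{-1/2}\n b_{m+1}+R^{1/2}\n b_m\quad\text{and}\quad\n{\pi f}_m+R^{-1/2}\n{f-\pi f}_m .
\]
In these norms $*F_{A_0}$ has size at most $CR^{-1/2}$. On the ball of radius $R^{-1/4}$ the Lipschitz constant of $\mathcal N$ is at most $CR^{-1/4}$. So there is a solution of norm at most $CR^{-1/2}$, and it depends continuously on $R$.

Its linearization differs from $L^0+RM$ by an operator $H^1\to L^2$ of norm at most $CR^{-1/2}$. By Lemmas \ref{gap} and \ref{spec} it has a single eigenvalue $\nu\to0$ in $[-\kappa,\kappa]$, with unit eigenvector $u=v_0/\n{v_0}+o(1)$, and its shift by $\kappa$ has the sign $\eps_\cM$.

In \eqref{tangent} we have $f=R(\dot\fF+o(1))$, and $\dot c$ has no spinor component. The derivative of $\n\Phi^2$ along \eqref{tangent} is therefore
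\[
-2\,\eps_\cM R^2\bigl(\ip{\dot\fF}{v_0}+o(1)\bigr).
\]
Since $\n\Phi\to\infty$ as $R\to\infty$, the solutions sweep out an end $\cM$. It is oriented towards its open end if and only if $\eps_\cM\chi(\fI)=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Combine Propositions \ref{inst}, \ref{mono}, and \ref{parity}:
\[
\Delta(\cI)=-\eps_\cI\,\chi(\fI)=-\sign(B)\,\eps_\cM\,\chi(\fI)=-\sign(B)\,\Delta(\cM).\qedhere
\]
\end{proof}

\section{Relation to harmonic $\Z_2$ spinors and the Donaldson--Segal program}\label{S8}

Suppose that the $\phi_t$ are torsion-free and $(r,k)=(2,1)$. By Proposition \ref{conn}, $S^+$ is the spinor bundle of $P$ with its spin connection. The ADHM equation splits into the Seiberg--Witten equation with two spinors and the linear equation $\fD_N\zeta=0$ on $N$. The operator $\fD_N$ governs the deformations of $P$. A Fueter section consists of an element of $\ker\fD_N$ and a nowhere vanishing harmonic spinor $\Psi\in\Gamma(\mathrm{Re}(S_{\mathfrak s}\otimes E))$, for some spin structure $\mathfrak s$; see \cite[Section 3]{DW21}. It is regular if and only if $\fD_N$ is invertible and $\Psi$ spans the kernel at a transverse spectral crossing.

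Use $s$ to identify $N$ with $\R\oplus T^*P$, as in the definition of $M_s$. Then $-\fD_N$ has the symbol of $\fd$. For $0<\kappa\ll1$ set
\begin{equation}\label{oP}
o(P):=\ff(P,s)\,(-1)^{\SF(\fd+\kappa\,\to\,-\fD_N)} .
\end{equation}
This is Joyce's orientation of $P$ \cite[Section 3.2]{Joy}, up to the convention for treating $\ker\fd$.

\begin{proof}[Proof of Theorem \ref{B}]
The Dirac operator of \cite{DW21} is $-\fD$, so $\chi(\Psi)=-\chi(\fI)$. We compute $\eps_\cM$ from \eqref{epsP}, along a path in two stages.

In the first stage we remove $RM_s$. This only affects the summand $N\oplus(\R\oplus T^*P)$. There, for $R\gg1$, the reference operator is homotopic through invertible operators to the value at $\theta=0$ of
\[
\begin{pmatrix}-\fd-\theta\kappa&(1-\theta)R\\(1-\theta)R&\fd+\theta\kappa\end{pmatrix},\qquad\theta\in[0,1].
\]
The square of this operator is $(\fd+\theta\kappa)^2+(1-\theta)^2R^2$, so it is invertible for all $\theta$. From $\theta=1$ we continue to $\fD_N\oplus(\fd+\kappa)$. Together with $\ff(P,s)$, this stage contributes $o(P)$.

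In the second stage we add $RM$. This does not affect $N$. On the other summands it is the path from the linearization of the Seiberg--Witten equation with two spinors at $(0,A_0)$ to that at $(R\Psi,A_0)$, both shifted by $\kappa$. By \cite[Definition 4.6 and Step 2 of the proof of Proposition 6.4]{DW21}, its spectral flow satisfies $(-1)^{\SF}=-\sigma(\Psi)$.

Hence $\Delta(\cM)=\eps_\cM\chi(\fI)=o(P)\chi(\Psi)\sigma(\Psi)$, in agreement with \cite[Theorem 4.9]{DW21}. Now apply Theorem \ref{A}.
\end{proof}

In Joyce's scenario \cite[Example 8.5]{Joy} two associatives are born together and later annihilate each other. They trace out a circle $C$ of triples $(t,B,P)$. Orient $C$ such that the local degree of $t$ is $\sign(B)\,o(P)$ at unobstructed points. The metric on $P$ and $B|_P$ then describe a path of parameters, which closes up to isomorphism.

Assume that this path is generic in the sense of \cite[Definition 4.1]{DW21}, and that harmonic spinors occur only at points at which $B$ and $P$ are unobstructed and $t$ is a local coordinate on $C$. Set
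\[
\omega(C):=\sum\chi_C(\Psi)\,\sigma(\Psi).
\]
The sum runs over the harmonic spinors along $C$, for all spin structures, and $\chi_C$ is the sign of the crossing with respect to the orientation of $C$.

\begin{cor}\label{joyce}
The jumps of the ends $\cI$ associated with the harmonic spinors along $C$ add up to $-\omega(C)$. If $b_1(P)>1$ and there is no singular harmonic $\Z_2$ spinor along $C$, then they add up to zero, whatever the spectral flow around $C$ is.
\end{cor}

\begin{proof}
We have $\chi_C=\sign(B)\,o(P)\,\chi$, so the first assertion follows from Theorem \ref{B}. Under the additional hypotheses, \cite[Theorem 4.9]{DW21} identifies $\omega(C)$ with the change in the total count of Seiberg--Witten solutions between the ends of the path. The parameters at the two ends are isomorphic, so this change is zero.
\end{proof}

This removes the contradiction derived from the spectral flow. A different obstruction takes its place. Let $\mathcal P$ be the space of metrics and $\SU(2)$--connections on $P$, and let $\mathcal W\subset\mathcal P$ be the set of parameters which admit a harmonic spinor. By Theorem \ref{B}, a counterterm $\sign(B)\,o(P)\,w$ cancels the jumps $\Delta(\cI)$ if $w$ jumps by $\chi(\Psi)\sigma(\Psi)$ at each nowhere vanishing harmonic spinor. It can do so in no other way.

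\begin{cor}
If $b_1(P)>1$, then no locally constant function $w\colon\mathcal P\setminus\mathcal W\to\R$ has these jumps.
\end{cor}

\begin{proof}
By \cite[Theorem 9.5 and Proposition 9.7]{DW21} there is a loop in $\mathcal P$ which meets $\mathcal W$ only in transverse crossings with nowhere vanishing spinors, and for which $\sum\chi\sigma=\pm2$. The jumps of a function around a loop add up to zero.
\end{proof}

Thus every weight defined on $\mathcal P$ in the manner envisaged by Donaldson and Segal needs additional walls. The Seiberg--Witten count has such walls, at the singular harmonic $\Z_2$ spinors. By Theorem \ref{A}, the success of the proposal of Haydys and Walpuski now depends on what happens to $G_2$--instantons at these and other singular degenerations.

\end{document}
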